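\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SLE}{{\rm SLE}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{A short proof of the existence of the $\SLE_8$ curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the chordal Loewner chain driven by $\sqrt{8}B$, where $B$ is a standard Brownian motion. We give a short proof that it is a.s.\ generated by a continuous curve. The tools are It\^o's formula, the Koebe distortion theorem, and an estimate for a one-dimensional Gaussian random walk. The proof works for every $\kappa>0$. It does not use the uniform spanning tree, imaginary geometry, or the existence of the curve for other values of $\kappa$. By a separate short argument, we also recover the theorem of Ambrosio and Miller that the laws of whole-plane space-filling $\SLE_\kappa$, parameterized by Lebesgue measure, are tight for $\kappa\in[4+\nu,8)$.
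\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\parindent 0 pt
\setlength{\parskip}{0.20cm plus1mm minus1mm}

\section{Introduction}

The Schramm-Loewner evolution ($\SLE_\kappa$) was introduced in~\cite{Sch} in order to describe the scaling limits of interfaces in critical planar models. Its chordal version is defined from the Loewner equation in the upper half-plane $\HH$,
\begin{equation}
\label{eqn:loewner}
\partial_t g_t(z)=\frac{2}{g_t(z)-W_t},\qquad g_0(z)=z,
\end{equation}
with $W=\sqrt{\kappa}B$ for a standard Brownian motion $B$. The solution exists until a time $T_z$, at which we say that $z$ is swallowed, and $g_t$ maps $H_t=\{z\in\HH:T_z>t\}$ conformally onto $\HH$. No curve appears in this definition. The chain $(g_t)$ is \emph{generated by a continuous curve} if there is a continuous $\eta\colon[0,\infty)\to\HH\cup\R$ such that $H_t$ is the unbounded component of $\HH\setminus\eta([0,t])$ for all $t$.

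Rohde and Schramm~\cite{RS} proved that such a curve exists when $\kappa\neq8$. For $\kappa=8$, Lawler, Schramm, and Werner~\cite{LSW} obtained it from the scaling limit of the uniform spanning tree, and the introduction of~\cite{RS} asks for a more direct analytic proof. Ambrosio and Miller~\cite{AM} found a proof which stays in the continuum. They use imaginary geometry to show that space-filling $\SLE_\kappa$ is tight as $\kappa\uparrow8$, and then identify the limit. We will instead work directly with~\eqref{eqn:loewner}, at a single value of $\kappa$.

\begin{theorem}
\label{thm:curve}
Chordal $\SLE_\kappa$ is a.s.\ generated by a continuous curve for every $\kappa>0$, and in particular for $\kappa=8$.
\end{theorem}

Let us explain the difficulty at $\kappa=8$ and how we get around it. Put
\begin{equation}
\label{eqn:delta}
f_t(z)=g_t^{-1}(z+W_t)\qquad\text{and}\qquad \delta_n(t)=e^{-n}|f_t'(ie^{-n})|,\quad n\geq0 .
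\end{equation}
Up to a constant factor, $\delta_n(t)$ is the length of the $n$th piece of the hyperbolic geodesic $y\mapsto f_t(iy)$. The curve exists if $\sum_n\delta_n(t)$ converges locally uniformly in $t$. For $\kappa\neq8$ the quantity $\sup_{t\leq1}\delta_n(t)$ decays exponentially in $n$. For $\kappa=8$ it decays only about as fast as $n^{-1/4}$, which is not summable; see~\cite{KMS} and~\cite[Section~2.2]{Yuan}. We will show, however, that no single time is bad at many scales. More precisely, a.s.\ for all large $k$,
\begin{equation}
\label{eqn:count}
\#\{n\geq1:\delta_n(t)\geq e^{-k}\}<k^4\qquad\text{for every } t\in[0,1].
\end{equation}
The reason is that, for fixed $t$, the sequence $\log\delta_n(t)$ can be compared with a Gaussian random walk with negative drift. At scale $n$ there are about $e^{2n}$ different times to consider, and at $\kappa=8$ this factor exactly pays for removing the drift. What is left is a centered walk, which cannot visit an interval very often without also going above it.

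Two ideas here come from earlier work. The random walk is the sequence of semicircle averages in Sheffield's coupling of the reverse Loewner flow with the Gaussian free field~\cite[Theorem~1.2]{She}. We need only the It\^o computation behind the coupling, and we include it. (Couplings of this kind were used in~\cite{KMS} to study the regularity of $\SLE_8$, with the existence of the curve as an input.) Bounding a sum along every ray by counting visits below a barrier is the method of A\"id\'ekon, Hu, and Shi~\cite{AHS} for critical branching random walks; they report that Mallein found a similar argument for branching Brownian motion. What we add is the comparison between the walk and the lengths $\delta_n(t)$, and an induction on the length of the geodesic which supplies the barrier.

The proof of Theorem~\ref{thm:curve} does not need the compactness theorem of~\cite{AM}. That theorem is of independent interest, so we give a shorter proof of it as well. Compactness is meant in the sense of tightness, as in~\cite[Proposition~5.1]{AM}.

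\begin{theorem}
\label{thm:compact}
Fix $\nu,T>0$. Let $\eta$ be a whole-plane space-filling $\SLE_\kappa$ from $\infty$ to $\infty$, parameterized by Lebesgue measure, with $\eta(0)=0$. The laws of $\eta|_{[0,T]}$ for $\kappa\in[4+\nu,8)$ form a relatively compact family of probability measures on the space of continuous curves $[0,T]\to\CC$ with the uniform distance.
\end{theorem}

\subsection*{Outline}

Section~\ref{sec:prelim} collects deterministic facts about Loewner chains and conformal maps. We construct the random walk in Section~\ref{sec:walk} and use it in Section~\ref{sec:uniform} to obtain an estimate which is uniform in time. Theorem~\ref{thm:curve} follows in Section~\ref{sec:curve}. Theorem~\ref{thm:compact} is proved in Section~\ref{sec:compact}, which is independent of Sections~\ref{sec:walk}--\ref{sec:curve} and is the only place where we quote results from imaginary geometry.

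\section{Preliminaries}
\label{sec:prelim}

In this section $W$ is any continuous function with $W_0=0$.

\subsection{Loewner chains}

The functions $f_t(z)$ and $f_t'(z)$ are jointly continuous on $[0,\infty)\times\HH$. We will use the following deterministic criterion.

\begin{lemma}[{\cite[Theorem~4.1]{RS}}]
\label{lem:criterion}
If $\eta(t)=\lim_{y\downarrow0}f_t(iy)$ exists for all $t\geq0$ and is continuous in $t$, then $(g_t)$ is generated by $\eta$.
\end{lemma}

Fix $t$. For $s\in[0,t]$ put $Z_s(z)=g_{t-s}(f_t(z))-W_{t-s}$ and $\wt W_s=W_{t-s}-W_t$. Then $Z$ solves the reverse Loewner equation:
\begin{equation}
\label{eqn:reverse}
Z_s(z)=z-\int_0^s\frac{2}{Z_r(z)}\,dr-\wt W_s,\qquad Z_t=f_t .
\end{equation}
If $|W|\leq M$ on $[0,t]$ and $z=x+iy\in\HH$, then
\begin{equation}
\label{eqn:basic}
|\re f_t(z)|\leq|x|+M,\qquad y\leq\im f_t(z)\leq\sqrt{y^2+4t},\qquad \bigl|\log|f_t'(z)|\bigr|\leq\frac{2t}{y^2}.
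\end{equation}
The first bound holds because $\re g_s(w)$ moves away from $[-M,M]$ if it starts outside this interval. The other two follow from $0\leq\partial_s(\im Z_s)^2\leq4$ and $\partial_s\log Z_s'=2/Z_s^2$.

\subsection{Distortion estimates}

Let $d$ be the hyperbolic distance in $\HH$, with length element $|dz|/\im z$. For an injective holomorphic $f\colon\HH\to\HH$ write $D_f(z)=|f'(z)|\im z$, so that $\delta_n(t)=D_{f_t}(ie^{-n})$. The Schwarz lemma and Koebe's distortion and growth theorems~\cite{Pom} give, respectively,
\begin{gather}
D_f(z)\leq\im f(z),\label{eqn:schwarz}\\
|\log D_f(z)-\log D_f(w)|\leq2d(z,w),\label{eqn:distortion}\\
|f(z)-f(w)|\geq\frac{D_f(z)}{2}\,\frac{|z-w|}{|z-\ol w|}.\label{eqn:growth}
\end{gather}
By~\eqref{eqn:basic} and~\eqref{eqn:schwarz},
\begin{equation}
\label{eqn:delta_bounds}
\delta_n(t)\leq3\quad\text{and}\quad\delta_0(t)\geq e^{-4}\qquad\text{for all } n\geq0,\ t\in[0,2].
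\end{equation}

\begin{lemma}
\label{lem:stable}
Suppose that $t\leq u\leq t+e^{-2n}$ and that $|W_s-W_t|\leq e^{-n}$ for $s\in[t,u]$. Then $e^{-7}\leq\delta_j(u)/\delta_j(t)\leq e^7$ for all $0\leq j\leq n$.
\end{lemma}

\begin{proof}
We have $f_u=f_t\circ\varphi$, where $\varphi$ is the map $f_{u-t}$ for the driving function $W_{t+\cdot}-W_t$. Let $y=e^{-j}$ and $w=\varphi(iy)$. By~\eqref{eqn:basic} we have $|\re w|\leq y\leq\im w\leq\sqrt5y$ and $|\log|\varphi'(iy)||\leq2$. In particular $d(iy,w)\leq2$. Since $\delta_j(u)=(y/\im w)|\varphi'(iy)|D_{f_t}(w)$, the claim follows from~\eqref{eqn:distortion}.
\end{proof}

\subsection*{Notation}

In Sections~\ref{sec:walk}--\ref{sec:curve} we fix $\kappa>0$, take $W=\sqrt\kappa B$, and set
\[
a=\frac{2}{\sqrt\kappa},\qquad Q=\frac{2}{\sqrt\kappa}+\frac{\sqrt\kappa}{2},\qquad\mu=a+Q .
\]
Note that $Q\geq2$ and $\mu^2\geq8$, and that $\mu^2=8$ exactly when $\kappa=8$. The letters $c,C$ denote positive constants which may change from line to line. In these sections they depend only on $\kappa$ and on the bound $M$ imposed on $|W|$.

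\section{Comparison with a random walk}
\label{sec:walk}

In this section the time $t$ is fixed. We show that by adding Gaussian noise to quantities comparable to $\log\delta_j(t)$, one obtains an exact random walk.

\begin{proposition}
\label{prop:walk}
Fix $t\in[0,2]$. One can couple $W$ with a sequence $(U_j)_{j\geq0}$ so that the following hold.
\begin{enumerate}[(i)]
\item\label{it:law} $U_0=0$, and the increments of $U$ are independent Gaussians with mean $-\mu$ and variance $2$.
\item\label{it:moments} For each $M>0$, on the event that $|W|\leq M$ on $[0,t]$, we have for all $j\geq1$ that
\[
\E[e^{U_j}\,|\,W]\leq C\delta_j(t)\qquad\text{and}\qquad\E[e^{-U_j}\,|\,W]\leq C\delta_j(t)^{-\mu-1}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sigma_j$ be the uniform probability measure on $\{z\in\HH:|z|=e^{-j}\}$, and let $G(z,w)=-\log|z-w|-\log|z-\ol w|$. For a conformal map $f$ from $\HH$ into $\HH$ and a signed measure $\rho$, put
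\[
m(f,\rho)=\int\bigl(a\log|f(z)|+Q\log|zf'(z)|\bigr)\rho(dz),\qquad
v(f,\rho)=\iint G(f(z),f(w))\,\rho(dz)\rho(dw).
\]

{\it Step 1: Bounds on semicircles.} Write $f=f_t$ and $\delta_j=\delta_j(t)$, and suppose that $|W|\leq M$ on $[0,t]$. By~\eqref{eqn:basic}, $|f|\leq M+4$ on the unit half-disk. Let $z,w\in\HH$ with $|z|=e^{-j}$ and $|w|\leq1$. Then $d(z,ie^{-j})\leq\omega(z):=\log(2|z|/\im z)$, so~\eqref{eqn:schwarz}--\eqref{eqn:growth} give
\begin{gather*}
\bigl|\log|zf'(z)|-\log\delta_j\bigr|\leq3\omega(z),\qquad \log\delta_j-2\omega(z)\leq\log|f(z)|\leq C,\\
-C\leq G(f(z),f(w))\leq-2\log|f(z)-f(w)|\leq-2\log\delta_j+4\omega(z)+2\log\frac{2|z-\ol w|}{|z-w|}.
\end{gather*}
The singularities in these bounds are logarithmic. Hence $m(f,\rho)$ and $v(f,\rho)$ converge absolutely whenever $\rho$ is a finite linear combination of the $\sigma_j$. This holds for every $W$, since we can take $M=\sup_{[0,t]}|W|$.

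By scaling, the integrals of the error terms against $\sigma_j$ and $\sigma_j\otimes\sigma_j$ do not depend on $j$. We use the lower bound on $G$ for the terms involving $\sigma_j\otimes\sigma_0$, and recall from~\eqref{eqn:delta_bounds} that $|\log\delta_0|\leq4$. With $\rho_j=\sigma_j-\sigma_0$, this yields
\begin{equation}
\label{eqn:mv}
\mu\log\delta_j-C\leq m(f,\rho_j)\leq Q\log\delta_j+C,\qquad v(f,\rho_j)\leq-2\log\delta_j+C.
\end{equation}

{\it Step 2: Construction of $U$ and proof of~\eqref{it:moments}.} A compactly supported signed measure of total mass zero has nonnegative logarithmic energy, provided the energy integral converges absolutely~\cite[Lemma~I.1.8]{ST}. Now $2v(f,\rho)$ is the energy of the sum of $f_*\rho$ and its reflection in $\R$. So $v(f,\rho)\geq0$ when $\rho$ has total mass zero. We can therefore define $U$, conditionally on $W$, to be the Gaussian sequence for which each finite sum $\sum_j\lambda_jU_j$ has mean $m(f_t,\rho)$ and variance $v(f_t,\rho)$, where $\rho=\sum_j\lambda_j\rho_j$. By~\eqref{eqn:mv},
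\[
\E[e^{U_j}\,|\,W]\leq C\delta_j^{Q-1}\qquad\text{and}\qquad\E[e^{-U_j}\,|\,W]\leq C\delta_j^{-\mu-1}.
\]
Since $Q\geq2$ and $\delta_j\leq3$, this proves~\eqref{it:moments}.

{\it Step 3: Proof of~\eqref{it:law}.} This is the computation from~\cite{She}. In~\eqref{eqn:reverse} we have $\wt W=\sqrt\kappa\wt B$ for a standard Brownian motion $\wt B$ on $[0,t]$. It\^o's formula gives
\[
d\log Z_s=-\frac{2+\kappa/2}{Z_s^2}\,ds-\frac{\sqrt\kappa}{Z_s}\,d\wt B_s,\qquad d\log Z_s'=\frac{2}{Z_s^2}\,ds,
\]
and direct differentiation gives, for $z\neq w$,
\[
\partial_sG(Z_s(z),Z_s(w))=-\re\frac{2}{Z_s(z)}\,\re\frac{2}{Z_s(w)} .
\]
Let $\rho=\sum_j\lambda_j\rho_j$. Define $\rho^\ep$ in the same way, but with each $\sigma_j$ (including $\sigma_0$) replaced by the uniform probability measure on the arc where $\arg z\in[\ep,\pi-\ep]$. On the support of $\rho^\ep$ the function $1/Z_s$ is bounded by a deterministic constant, so we may integrate the identities above against $\rho^\ep$. The drift terms in $m$ cancel because $a(2+\kappa/2)=2Q$. With $h_s=\int\re(2/Z_s)\,d\rho^\ep$ we get
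\[
d\,m(Z_s,\rho^\ep)=-h_s\,d\wt B_s,\qquad d\,v(Z_s,\rho^\ep)=-h_s^2\,ds .
\]
Thus $\exp(i\,m(Z_s,\rho^\ep)-\frac12v(Z_s,\rho^\ep))$ is a local martingale. Its modulus is at most $1$, so it has the same expectation at $s=t$ as at $s=0$. We let $\ep\to0$, using the absolute convergence from Step~1 and then bounded convergence. This gives
\[
\E\Bigl[e^{i\sum_j\lambda_jU_j}\Bigr]=\E\Bigl[e^{i\,m(f_t,\rho)-v(f_t,\rho)/2}\Bigr]=e^{i\,m(\mathrm{id},\rho)-v(\mathrm{id},\rho)/2}.
\]
Finally, $m(\mathrm{id},\rho_j)=-\mu j$ and $\int G(z,w)\sigma_j(dw)=-2\log\max(|z|,e^{-j})$. So $U$ is Gaussian with $\E[U_j]=-\mu j$ and $\operatorname{Cov}(U_j,U_l)=2\min(j,l)$, which is~\eqref{it:law}.
\end{proof}

\section{Uniform estimate for the number of large scales}
\label{sec:uniform}

We now state and prove the main estimate. For $M>0$ and integers $k,n,N\geq1$, let $E_t(M,k,n,N)$ be the event that
\begin{itemize}
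\item $|W|\leq M$ on $[0,t]$,
\item $\sum_{j=1}^n\delta_j(t)\leq e^k$, and
\item the set $J=\{1\leq j\leq n:\delta_j(t)\geq e^{-k}\}$ contains $n$ and has at least $N$ elements.
\end{itemize}
The second condition will keep the walk below a barrier. We will remove it in Section~\ref{sec:curve}.

\begin{proposition}
\label{prop:uniform}
For each $M>0$ there are $c,C>0$ such that for all $k\geq C$ and $N\geq1$,
\[
\sum_{n\geq1}\p\bigl[E_t(M,k,n,N)\text{ occurs for some }t\in[0,1]\bigr]\leq\exp\bigl(Ck-cN/k^2\bigr).
\]
\end{proposition}

We begin with the corresponding statement for the walk.

\begin{lemma}
\label{lem:visits}
Let $U$ be as in Proposition~\ref{prop:walk}\eqref{it:law}. For integers $b,n,N\geq1$, let $A_n(b,N)$ be the event that $\max_{j\leq n}U_j\leq b$ and that the set $\{1\leq j\leq n:U_j\geq-b\}$ contains $n$ and has at least $N$ elements. Then
\[
\sum_{n\geq1}e^{2n}\p[A_n(b,N)]\leq Cb^2\exp\bigl(\mu b/2-cN/b^2\bigr).
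\]
\end{lemma}

\begin{proof}
Let $\p^*$ be the law under which the increments have mean $0$ and variance $2$. On the first $n$ steps, the density of $\p$ with respect to $\p^*$ is $\exp(-\mu U_n/2-\mu^2n/4)$. As $\mu^2\geq8$, this is at most $e^{\mu b/2-2n}$ on $A_n(b,N)$.

Let $V$ be the number of visits of $(U_j)_{j\geq1}$ to $[-b,b]$ before it first exceeds $b$. On $A_n(b,N)$, time $n$ is one of these visits and $V\geq N$. The sum in the statement is therefore at most $e^{\mu b/2}\E^*[V\one_{\{V\geq N\}}]$.

Under $\p^*$, from any point of $[-b,b]$, the walk is above $b$ after $b^2$ steps with probability at least $q=\p[B_1>\sqrt2]$. By the strong Markov property, $\p^*[V>lb^2]\leq(1-q)^l$ for all integers $l\geq0$. Hence $\E^*[V\one_{\{V\geq N\}}]\leq Cb^2e^{-cN/b^2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:uniform}]
{\it Step 1: A fixed time.} Fix $t\in[0,2]$, take the coupling from Proposition~\ref{prop:walk}, and let $b_k=\lceil\mu+4\rceil k$. The event $E_t(M,k,n,N)$ is determined by $W$, and on it we have $\#J\leq e^{2k}$. On this event, $A_n(b_k,N)$ can fail only if $U_j>b_k$ for some $j\leq n$ or $U_j<-b_k$ for some $j\in J$. By Markov's inequality, the conditional probability of this given $W$ is at most
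\[
Ce^{-b_k}\Bigl(\sum_{j=1}^n\delta_j(t)+\sum_{j\in J}\delta_j(t)^{-\mu-1}\Bigr)\leq Ce^{-b_k}\bigl(e^k+e^{(\mu+3)k}\bigr).
\]
This is at most $1/2$ once $k$ exceeds a constant. For such $k$ we conclude that
\begin{equation}
\label{eqn:fixed}
\p[E_t(M,k,n,N)]\leq2\,\p[A_n(b_k,N)]\qquad\text{for all }t\in[0,2].
\end{equation}

{\it Step 2: All times.} Let $\tau$ be the first $t\in[0,1]$ at which $E_t(M,k,n,N)$ occurs, with $\tau=\infty$ if there is none. This is the hitting time of a closed set by a continuous adapted process. So $\tau$ is a stopping time, and the event occurs at time $\tau$ if $\tau<\infty$.

By the strong Markov property and scaling, given $\tau<\infty$, we have $|W-W_\tau|\leq e^{-n}$ on $[\tau,\tau+e^{-2n}]$ with a probability $c>0$ that depends only on $\kappa$. In that case Lemma~\ref{lem:stable} shows that $E_u(M+1,k+7,n,N)$ occurs for every $u$ in this interval. By Fubini's theorem and~\eqref{eqn:fixed},
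\[
ce^{-2n}\,\p[\tau<\infty]\leq\int_0^2\p[E_u(M+1,k+7,n,N)]\,du\leq4\,\p[A_n(b_{k+7},N)].
\]
We multiply by $e^{2n}$, sum over $n$, and apply Lemma~\ref{lem:visits}.
\end{proof}

\section{Continuity of $\SLE_8$: proof of Theorem~\ref{thm:curve}}
\label{sec:curve}

By~\eqref{eqn:distortion}, for $0<y\leq e^{-n}$ we have
\[
|f_t(iy)-f_t(ie^{-n})|\leq\int_0^{e^{-n}}|f_t'(ir)|\,dr\leq e^2\sum_{j\geq n}\delta_j(t).
\]
Each function $t\mapsto f_t(iy)$ is continuous. By Lemma~\ref{lem:criterion} and Brownian scaling, it is therefore enough to show that $\sum_j\delta_j(t)$ a.s.\ converges uniformly in $t\in[0,1]$. We may fix $M$ and work on the event that $|W|\leq M$ on $[0,1]$.

Apply Proposition~\ref{prop:uniform} with $N=k^4$. The bound $e^{Ck-ck^2}$ is summable in $k$. By the Borel-Cantelli lemma, there is a.s.\ an integer $K\geq C$ such that $E_t(M,k,n,k^4)$ fails for all $k\geq K$, $n\geq1$, and $t\in[0,1]$. Put $r_k=\sum_{l>k}l^4e^{1-l}$. By increasing $K$, we may assume that $3K^4+r_K+3\leq e^K$.

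Fix $t\in[0,1]$ and let $\ell_n=\sum_{j=1}^n\delta_j(t)$. We show by induction that $\ell_n\leq e^K$ for all $n$. This is clear for $n=0$. If it holds for $n$, then
\begin{equation}
\label{eqn:count_n}
\#\{1\leq j\leq n:\delta_j(t)\geq e^{-k}\}<k^4\qquad\text{for all }k\geq K.
\end{equation}
Indeed, otherwise $E_t(M,k,n',k^4)$ would occur, with $n'$ the largest element of this set. We now group the terms of $\ell_n$ by size. Those which are at least $e^{-K}$ contribute at most $3K^4$, by~\eqref{eqn:delta_bounds}. For each $l>K$, those in $[e^{-l},e^{1-l})$ contribute at most $l^4e^{1-l}$. Hence
\[
\ell_{n+1}\leq\ell_n+3\leq3K^4+r_K+3\leq e^K,
\]
which completes the induction. In particular,~\eqref{eqn:count_n} holds for all $n$ and all $t\in[0,1]$. This proves~\eqref{eqn:count} for $k\geq K$.

Next apply Proposition~\ref{prop:uniform} with $N=1$, together with the Borel-Cantelli lemma in $n$. A.s., for each $k\geq K$ there is an $n_k$ such that $E_t(M,k,n,1)$ fails for all $n\geq n_k$ and $t\in[0,1]$. We know that the first two conditions in the definition of this event hold. So $\delta_n(t)<e^{-k}$ for all such $n$ and $t$. Grouping the terms by size as before, we get
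\[
\sup_{t\in[0,1]}\sum_{n\geq n_k}\delta_n(t)\leq r_k .
\]
Since $r_k\to0$, the series converges uniformly. \qed

\section{Compactness: proof of Theorem~\ref{thm:compact}}
\label{sec:compact}

In this section $\kappa\in[4+\nu,8)$, the curve $\eta$ is as in Theorem~\ref{thm:compact}, and the constants $c,C$ depend only on $\nu$. We will bound $\E[|\eta(1)|^4]$ uniformly in $\kappa$ and apply Kolmogorov's criterion.

Stationarity of the increments has been used to study the regularity of $\SLE$ in~\cite{Zhan,HY}. The idea of running the counterflow line backwards and making repeated attempts to enclose a region is taken from~\cite[Lemma~3.1]{GHM} and~\cite[Lemma~4.3]{AM}. Our argument is shorter because it has to control only one increment, and because it asks the curve to enclose some area rather than a ball.

\subsection{Space-filling $\SLE_\kappa$}

The curve $\eta$ is constructed in~\cite[Section~1.2.3]{MS} and~\cite[Section~1.4.1]{DMS}; see also~\cite[Section~3.6]{GHS}. We use the following properties. Each is a statement about a fixed $\kappa\in(4,8)$, and none is an estimate.

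\begin{enumerate}[(a)]
\item\label{it:sym} \emph{Symmetries.} For $s\in\R$ and $\lambda>0$, the curve $\eta(s+\lambda\,\cdot)-\eta(s)$ has the law of $\sqrt\lambda\,\eta$ (for the stationarity, see~\cite[Lemma~2.3]{HS}). A fixed $z$ is a.s.\ visited at a unique time $\tau_z$, and both of the curves $\eta(\tau_z\pm\cdot)-z$ have the law of $\eta$.

\item\label{it:cf} \emph{The counterflow line}~\cite[Section~1.2]{MS}. On $(-\infty,0]$ the curve $\eta$ follows a whole-plane $\SLE_\kappa(\kappa-6)$ curve $\zeta$ from $\infty$ to $0$, which neither crosses nor retraces itself. Call a complementary component of $\zeta$ a \emph{bubble} if its boundary is drawn by only one of the two sides of $\zeta$. Whenever $\zeta$ finishes drawing the boundary of a bubble, $\eta$ fills the bubble before moving on.

\item\label{it:merge} \emph{Merging of boundaries}~\cite[Section~1.2]{MS}. The left boundary of $\eta((-\infty,\tau_z])$ is a curve from $z$ to $\infty$. If $\tau_z<0$, then the left boundaries from $z$ and from $0$ merge at a point through which $\zeta$ passes while $\eta$ runs over $[\tau_z,0]$. The same is true of right boundaries. Reversing the time of $\eta$ exchanges left and right boundaries.

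\item\label{it:rev} \emph{Reversibility}~\cite[Theorem~1.20]{MS}. The time reversal $\xi$ of $\zeta$ is a whole-plane $\SLE_\kappa(\kappa-6)$ from $0$ to $\infty$.
\end{enumerate}

We parameterize $\xi$ by logarithmic capacity. Thus there is a conformal map $F_t(z)=e^tz+O(1)$ from $\{|z|>1\}$ onto the unbounded component of $\CC\setminus\xi((-\infty,t])$. The classical bounds for such maps~\cite{Pom} give
\begin{equation}
\label{eqn:exterior}
\sup_{s\leq t}|\xi(s)|\leq4e^t\qquad\text{and}\qquad|F_t'(z)|\geq e^t(1-|z|^{-2}).
\end{equation}
The tip of $\xi$ and its force point divide the boundary of this component into the left and right sides of $\xi$. The angle $\theta_t\in[0,2\pi]$ between their preimages under $F_t$ satisfies
\begin{equation}
\label{eqn:theta}
d\theta_t=\frac{\kappa-4}{2}\cot(\theta_t/2)\,dt+\sqrt\kappa\,dB_t .
\end{equation}
After a stopping time at which $\theta\in(0,2\pi)$, the curve $\xi$ evolves as a time-changed chordal $\SLE_\kappa$ aimed at the force point, until it separates that point from $\infty$~\cite[Theorem~3]{SW}.

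\subsection{Enclosing area}

\begin{lemma}
\label{lem:swallow}
There is an $r_0\in(0,1/4)$, depending only on $\nu$, such that the following holds with probability at least $1/3$. Before leaving $B(0,1/2)$, a chordal $\SLE_\kappa$ in $\HH$ swallows at least a quarter of the area of $B(ir_0,r_0/2)$.
\end{lemma}

\begin{proof}
Let $z\in B(i,1/2)$, $X_t=g_t(z)-W_t$, and $\alpha=1-4/\kappa\in[\nu/8,1/2]$. By It\^o's formula, up to time $T_z$ the process $\re((-iX_t)^\alpha)$ is a local martingale and $(\re X_t)^2-\kappa t$ is a local submartingale. Let $R\geq2$. The first process lies between $|X_t|^\alpha/2$ and $|X_t|^\alpha$, so $|X|$ reaches $R$ before time $T_z$ with probability at most $3R^{-\alpha}$. The second shows that the expected time until either $|X|$ reaches $R$ or $z$ is swallowed is at most $R^2/\kappa$. Hence $\p[T_z>R^3]\leq3R^{-\nu/8}+R^{-1}$, which is at most $1/4$ for a suitable $R=R(\nu)$.

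The hull at time $t$ lies within distance $2\sqrt t+\sup_{[0,t]}|W|$ of $0$. So there is an $R'=R'(\nu)>2$ such that each $z\in B(i,1/2)$ is swallowed before the curve leaves $B(0,R')$ with probability at least $1/2$. The swallowed fraction of $B(i,1/2)$ then has mean at least $1/2$, so it is at least $1/4$ with probability at least $1/3$. Now rescale by $r_0=1/(2R')$.
\end{proof}

Let $S_r$ be the time that $\eta$ takes to reach $0$ after the last visit of $\zeta$ to $\partial B(0,r)$.

\begin{lemma}
\label{lem:area}
For all $r>0$ we have $\p[S_r\leq1]\leq Ce^{-cr}$.
\end{lemma}

\begin{proof}
Since $S_r$ has the law of $r^2S_1$, it suffices to show that $\p[S_1<c\ep^4]\leq Ce^{-c/\ep^2}$ for small $\ep>0$. By~\eqref{eqn:exterior}, $\xi$ stays in $B(0,1)$ until time $-2$. By~\eqref{it:cf}, $S_1$ is therefore at least the total area of $\xi((-\infty,-2])$ and of the bubbles drawn by $\xi$ up to time $-2$. Starting at time $-3$, we make successive attempts to enclose area $c\ep^4$. Each attempt has two stages.

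First we wait, for time at most $\ep^2$, until $\theta\in[\ep,2\pi-\ep]$. The drift in~\eqref{eqn:theta} points towards $\pi$. So whatever the initial value of $\theta$, this happens with conditional probability at least $\p[B_1\geq1]$. If it does not happen, the attempt ends.

Suppose that it happens at time $s$. Let $\psi$ be the M\"obius map from $\HH$ onto $\{|z|>1\}\cup\{\infty\}$ with $|\psi'(0)|=\ep$ such that $F_s\circ\psi$ sends $0$ to the tip and $\infty$ to the force point. Its pole $p$ satisfies $|p|=2\sin(\theta_s/2)/\ep\geq0.9$. Hence, for $w\in\HH$ with $|w|\leq1/2$,
\begin{equation}
\label{eqn:mobius}
c\ep\leq|\psi'(w)|=\frac{\ep|p|^2}{|w-p|^2}\leq C\ep\qquad\text{and}\qquad|\psi(w)|^2-1=2|\psi'(w)|\im w .
\end{equation}
In the second stage we run $\xi$ until its preimage under $F_s\circ\psi$ leaves $B(0,1/2)$. The hull added in $\{|z|>1\}$ lies within distance $C\ep$ of $\psi(0)$, so this takes capacity time at most $C\ep^2$. The preimage is a chordal $\SLE_\kappa$ in $\HH$, and the two real half-lines correspond to the two sides of $\xi$. So the regions which it cuts off are mapped to bubbles. By~\eqref{eqn:exterior} and~\eqref{eqn:mobius}, we have $|(F_s\circ\psi)'|\geq c\ep^2$ on $B(ir_0,r_0/2)$. Lemma~\ref{lem:swallow} now shows that this stage encloses area at least $c\ep^4$ with conditional probability at least $1/3$.

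Each attempt thus lasts for time at most $C\ep^2$ and succeeds with conditional probability at least $c$ given the past. At least $c/\ep^2$ attempts are completed by time $-2$, and the claim follows.
\end{proof}

\subsection{Tightness of the laws}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
Fix $z\neq0$ and suppose that $-1\leq\tau_z<0$. Let $x$ be the point where the left boundaries from $z$ and $0$ merge. If $|x|\geq|z|/2$, then $S_{|z|/2}\leq1$ by~\eqref{it:merge}. Otherwise $|x-z|\geq|z|/2$, and the same conclusion holds for the curve $\eta(\tau_z-\cdot)-z$, by~\eqref{it:merge} applied to its right boundaries. By~\eqref{it:sym} and Lemma~\ref{lem:area},
\[
\p[-1\leq\tau_z\leq0]\leq2\,\p[S_{|z|/2}\leq1]\leq Ce^{-c|z|}.
\]
Using~\eqref{it:sym} and the fact that $\eta$ is parameterized by Lebesgue measure, we obtain
\[
\frac13\E[|\eta(1)|^4]=\E\int_{-1}^0|\eta(t)|^4\,dt=\int_\CC|z|^4\,\p[-1\leq\tau_z\leq0]\,dz\leq C .
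\]
By~\eqref{it:sym} again, $\E[|\eta(t)-\eta(s)|^4]\leq C|t-s|^2$ for all $s,t$, where $C$ depends only on $\nu$. Since $\eta(0)=0$, Kolmogorov's tightness criterion and Prokhorov's theorem complete the proof.
\end{proof}

\end{document}
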